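\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Orb}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\Nilp}{\mathcal{N}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\Tilt}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Duf}{\mathcal{D}}
\newcommand{\cell}{\mathbf{c}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{R\!\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Ind}{\operatorname{Ind}}
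\newcommand{\IC}{\operatorname{IC}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rk}{\operatorname{rk}}
\numberwithin{equation}{section}

\title[Nilpotent orbits and dimensions of modular representations]{Regular functions on nilpotent orbits and dimensions of modular irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the dimensions of all irreducible representations of a simple Lie algebra
in large positive characteristic. The irreducibles with a given nilpotent $p$-character
split into families labelled by distinguished involutions of the affine Weyl group.
For each family we give closed formulas for the number of its members and for their
common dimension. The formulas are finite sums involving ordinary affine Kazhdan-Lusztig
polynomials. Such formulas were known, by the work of Bezrukavnikov and Losev, for
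equivariantly irreducible modules, which are in general reducible. Our main tools are
Bezrukavnikov's perverse bimodules and the character of the algebra of regular
functions on a nilpotent orbit.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Nilpotent orbits and irreducible modules}
Let $G$ be a simple algebraic group of adjoint type over $\C$, let $\g$ be its Lie algebra,
and let $\Orb\subset\g$ be a nilpotent orbit. Include $e\in\Orb$ into an
$\mathfrak{sl}_2$-triple $(e,h,f)$. We write $Q$ for the centralizer of the triple and
$A$ for $Q/Q^\circ$.

A basic problem is to find the sizes of the irreducible objects attached to $\Orb$.
In characteristic $0$ these are the dimensions of the finite dimensional irreducible modules
over the finite W-algebra, and the Goldie ranks of primitive ideals. For integral central
characters they were studied by Losev in \cite{W_dim,nilp_quant}. The delicate point
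there is a scale factor that character formulas do not see. In \cite{nilp_quant} it is fixed
with the help of a quantization of $\C[\Orb]$, which provides an $A$-stable one-dimensional
module over the W-algebra.

This paper is about the counterpart of the problem over an algebraically closed field
$\F$ of characteristic $p\gg0$, which goes back to Kac and Weisfeiler, \cite{KW}.
The orbit $\Orb$ determines a nilpotent $p$-character $\chi$, and one asks for the
dimensions of the irreducible $\g_\F$-modules with this $p$-character. By Premet's theorem,
\cite{Premet1}, they are divisible by $p^{\dim\Orb/2}$. The quotients are the dimensions of
irreducible modules over the modular W-algebra, \cite{Premet2}.

Bezrukavnikov, Mirkovi\'c and Rumynin, \cite{BMR}, counted the irreducible modules.
Bezrukavnikov and Mirkovi\'c, \cite{BM}, proved Lusztig's conjecture identifying their
classes with a canonical basis in the K-theory of the Springer fiber. This basis is
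defined implicitly and does not give dimension formulas in general. Bezrukavnikov and
Losev, \cite{BL}, then found Kazhdan-Lusztig type character formulas for the modules that
are irreducible equivariantly with respect to the centralizer of a maximal torus in $Q$.
Such a module is a direct sum of irreducibles of equal dimension. The number of summands is
the size of an orbit of a finite group times the dimension of a projective representation
of the stabilizer. So a scale factor appears again, and \cite{BL} leaves it undetermined in
the general case.

We compute the dimensions of the irreducible modules themselves, for all $\g$ and all $\Orb$.

\subsection{Main results}\label{SS_main}
Let $\Phi\supset\Phi^+$, $W$ and $\Lambda$ be the roots, the positive roots, the Weyl group
and the weight lattice of $\g$. Fix a $W$-invariant Euclidean norm $|\cdot|$ on
$\Lambda_{\mathbb R}$. We assume that $h$ is dominant and set
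$$N:=|\Phi^+|,\quad m:=N-\tfrac12\dim\Orb,\quad \Phi_h:=\{\alpha\in\Phi^+\mid \alpha(h)\leqslant1\},$$
\begin{equation}\label{eq:b}
b_\Orb:=\sum_{I\subset\Phi_h}(-1)^{|I|}\Big|\sum_{\alpha\in I}\alpha\Big|^{2m}.
\end{equation}
Here $0^0=1$. The number $b_\Orb$ is extracted from the character of $\C[\Orb]$, and we will
see that it is nonzero.

The affine Weyl group $W^a:=W\ltimes\Z\Phi$ acts on $\Lambda_{\mathbb R}$ by affine
transformations. We write $t_\kappa$ for the translation by $\kappa$ and set
$y\cdot_p\lambda:=p\,y(\lambda/p)$. It is a Coxeter group generated by the reflections in the
walls of the alcove $\{\nu\mid 0<\langle\nu,\alpha^\vee\rangle<1 \text{ for }\alpha\in\Phi^+\}$.
Let $P_{y,w}$ be the Kazhdan-Lusztig polynomials. The elements
$$C_w:=\sum_y(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,y$$
form a basis of $\Z W^a$. Lusztig attached to $\Orb$ a two-sided cell $\cell\subset W^a$.
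Let $\Duf_\Orb$ be the finite set of distinguished involutions in $\cell$.

To $d\in\Duf_\Orb$ we assign a polynomial and a number. The polynomial is
\begin{equation}\label{eq:F}
F_d(\lambda):=\frac1{b_\Orb}\sum_{y\in W^a}(-1)^{\ell(y)}P_{y,d}(1)\,|\lambda-y\cdot_p\lambda|^{2m}.
\end{equation}
Now let $k$ be the least common multiple of the coefficients of the highest root. Thus $k=1$ in
type $A$, $k=2$ in types $B,C,D$, and $k$ always divides $60$. Consider the central element
$$z:=\prod_{\alpha\in\Phi}(1+t_\alpha+\ldots+t_\alpha^{k-1})\in\Z W^a.$$
Let $\gamma_d$ be the coefficient of $C_d$ in $zC_d$, and set
\begin{equation}\label{eq:n}
n_d:=\gamma_d\Big/\min_{d'\in\Duf_\Orb}\gamma_{d'}.
\end{equation}

For $\lambda\in\Lambda$, let $U^\chi_\lambda$ denote the quotient of $U(\g_\F)$ defined by the
$p$-character $\chi$ and by the Harish-Chandra character of the highest weight $\lambda-\rho$.
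Every irreducible module with $p$-character $\chi$ is a $U^\chi_\lambda$-module for some
$\lambda$ satisfying
\begin{equation}\label{eq:alcove}
0\leqslant\langle\lambda,\alpha^\vee\rangle\leqslant p\quad\text{for all }\alpha\in\Phi^+.
\end{equation}

\begin{Thm}\label{Thm:main}
Let $p\gg0$ and let $\lambda\in\Lambda$ satisfy (\ref{eq:alcove}). The irreducible
$U^\chi_\lambda$-modules split into families labelled by the elements $d\in\Duf_\Orb$ with
$F_d(\lambda)\neq0$. If the inequalities (\ref{eq:alcove}) are strict, then every $d$ occurs.
Moreover, the following holds.
\begin{enumerate}
\item The family labelled by $d$ is a single $A$-orbit and consists of $n_d$ modules.
\item Every module in this family has dimension
$$p^{\dim\Orb/2}\sqrt{F_d(\lambda)/n_d}.$$
\end{enumerate}
\end{Thm}

Part (1) is deduced from a more precise statement about the stabilizers. For a finite
dimensional $G$-module $U$ with weight spaces $U[\kappa]$, set
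$z_U:=\sum_\kappa\dim U[\kappa]\,t_{-\kappa}$.

\begin{Thm}\label{Thm:stab}
Let $Q_d\subset Q$ be the stabilizer of a module in the family labelled by $d$.
For every $U$, the coefficient of $C_d$ in $z_UC_d$ equals $\dim U^{Q_d}$.
\end{Thm}

By \cite{KW,FP}, an arbitrary $p$-character reduces to a nilpotent $p$-character of a Levi
subalgebra. So Theorem \ref{Thm:main} gives the dimensions of all irreducible
$\g_\F$-modules. The sums in (\ref{eq:F}) are finite for every orbit. In contrast, when $e$ is not
distinguished, the formulas of \cite{BL} are infinite sums of semiperiodic parabolic
Kazhdan-Lusztig polynomials. Our proof does not use those formulas. We note two limitations.
The bound on $p$ is inherited from \cite{BM} and is not explicit. Also, we compute dimensions
only, and not the characters of a maximal torus of $Q$, which \cite{BL} asks for as well.

The idea is to replace a family of modules $V$ with the bimodule $\bigoplus\End(V)$.
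Unlike an equivariantly irreducible module, it involves no unknown projective representation,
and its class is the single element $C_d$. Its multiplicity along $\Orb$ gives
$n_d(\dim V)^2$, and its tensor products with $G$-modules give $n_d$.

Several ingredients have well-known predecessors. Reading multiplicities off the leading terms of
character formulas is the method of Joseph, \cite{Joseph}, and of Barbasch and Vogan, \cite{BV},
in characteristic $0$. The description of the asymptotic Hecke algebra through equivariant
bundles on the square of a finite set, with the center acting by restriction of $G$-modules,
originates in conjectures of Lusztig, \cite{Lu4}. It was developed by Bezrukavnikov and Ostrik,
\cite{BO}, and the link between left cells and modular representations appears in \cite{BL}.
For finite W-algebras and integral central characters, the $A$-orbits were computed by Losev
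and Ostrik, \cite{LO}.

\subsection{Content of the paper}
Section \ref{S_orbits} deals with nilpotent orbits. We show that a suitable character
vanishes on $Q\setminus Q^\circ$, prove a formula for the multiplicity of an equivariant sheaf
along $\Orb$, and recall some facts about cells. In Section \ref{S_bimod} we state the results
of \cite{BMR,BM,B_Hecke} that we need. In Section \ref{S_proofs} we prove the main
theorems and discuss some consequences and examples.

\section{Preliminaries on nilpotent orbits}\label{S_orbits}
Let $\tG$ be the simply connected cover of $G$, let $\tf$ be the Cartan subalgebra, and
$r:=\dim\tf$. Let $B$ be the Borel subgroup corresponding to the negative roots and $\n$ the
nilradical of its Lie algebra. We write $\Nilp\subset\g$ for the nilpotent cone and
$\pi:\tN=G\times^B\n\rightarrow\Nilp$ for the Springer resolution, so that
$m=\dim\pi^{-1}(e)$. The line bundles $\Str(\kappa)$, $\kappa\in\Lambda$, are ample for strictly
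dominant $\kappa$. Their classes form a basis of $K_0^{\tG}(\tN)$. We write $V_\mu$ for the
irreducible $\tG$-module with highest weight $\mu$.

\subsection{Component groups}
Set $\St:=V_{(k-1)\rho}$. By the Weyl character formula, the $G$-module $\End(\St)$ has character
\begin{equation}\label{eq:St}
\prod_{\alpha\in\Phi}(1+e^\alpha+\ldots+e^{(k-1)\alpha}).
\end{equation}
In particular, $z=z_{\End(\St)}$.

\begin{Lem}\label{Lem:St}
For any subgroup $Q'$ with $Q^\circ\subset Q'\subset Q$, we have
$$\dim\End(\St)^{Q'}=[Q:Q']\cdot\dim\End(\St)^Q>0.$$
\end{Lem}
\begin{proof}
We claim that (\ref{eq:St}) vanishes at every semisimple $s\in Q\setminus Q^\circ$.
It is enough to find an eigenvalue $\zeta\neq1$ of $\operatorname{Ad}s$ with $\zeta^k=1$.

Let $T_1$ be a maximal torus of $Z_Q(s)^\circ$ and set $L:=Z_G(T_1)$. This is a Levi subgroup
containing $s$, and its Lie algebra contains $(e,h,f)$. Since $G$ is adjoint, the center $Z(L)$ is a
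torus. It contains $T_1$ and centralizes both $s$ and the triple, so $Z(L)=T_1$. As
$T_1\subset Q^\circ$, we get $s\notin Z(L)$. The connected center of $Z_L(s)^\circ$ also contains
$T_1$ and centralizes both $s$ and the triple. So it equals $T_1$ too.

Thus the image of $s$ in the adjoint group $L/Z(L)$ is nontrivial and has semisimple
centralizer. By the Borel-de Siebenthal classification, its component in each simple factor has order
$1$ or has order equal to a coefficient of the highest root of that factor. All such coefficients
divide $k$. This proves the claim.

Now compute $\dim\End(\St)^{Q'}$ by averaging the character over a maximal compact subgroup
of $Q'$. Only the identity component contributes, so the result is
$\dim\End(\St)^{Q^\circ}/[Q':Q^\circ]$. It is positive because the identity map is invariant.
\end{proof}

\subsection{Regular functions and multiplicities}
Let $x\in K_0^{\tG}(\pi^{-1}(\overline{\Orb}))$. The class $R\pi_*x$ is supported on
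$\overline{\Orb}$, and we write $\rk x$ for its multiplicity at the generic point of $\Orb$.

\begin{Prop}\label{Prop:rank}
The following is true.
\begin{enumerate}
\item If the image of $x$ in $K_0^{\tG}(\tN)$ is $\sum_\kappa a_\kappa[\Str(\kappa)]$, then
$$\sum_\kappa a_\kappa|\kappa|^{2m}=b_\Orb\rk x.$$
\item $b_\Orb\neq0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Consider the function $\varphi_x:=\sum_\kappa a_\kappa\sum_{u\in W}e^{u\kappa}$ on $\tf$.

{\it Step 1}. Let $\C^\times$ act on $\g$ and on the fibers of $\tN\to G/B$ by dilations.
The character of a finitely generated graded $\tG$-equivariant $\C[\g]$-module has the form
$$\frac{K}{(1-q)^r\prod_{\alpha\in\Phi}(1-qe^\alpha)},\qquad K\in\Z[\Lambda][q^{\pm1}].$$
Put $q=e^\hbar$ and expand $K$ at the origin of $\tf\times\C$. Suppose that the module is supported on
$\overline{\Orb}$, which has codimension $r+2m$ in $\g$. Then there are no terms of degree less than
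$r+2m$. The term of degree $r+2m$ is the multiplicity along $\Orb$ times a polynomial
depending only on $\Orb$, its multidegree. See, e.g., \cite[Section 6.6]{CG}.

{\it Step 2}. Forgetting the $\C^\times$-equivariance is surjective on $K_0$, by localization
and homotopy invariance. So we can lift $x$ to a class
$\tilde x\in K_0^{\tG\times\C^\times}(\pi^{-1}(\overline{\Orb}))$. Its image in the K-group of $\tN$ is
$\sum a_\kappa(q)[\Str(\kappa)]$ with $a_\kappa(1)=a_\kappa$. By the Borel-Weil-Bott theorem, the
numerator $K$ for $R\Gamma(\tN,\Str(\kappa))$ equals $(1-q)^rR_\kappa$, where
$$R_\kappa:=\sum_{u\in W}u\Big(e^\kappa\prod_{\alpha\in\Phi^+}\frac{1-qe^{-\alpha}}{1-e^{-\alpha}}\Big)
\in\Z[\Lambda][q].$$
At $q=1$ it specializes to $\sum_ue^{u\kappa}$. Apply Step 1 to $R\Gamma(\tilde x)$, divide by
$(1-q)^r$ and set $\hbar=0$. We obtain
\begin{equation}\label{eq:lead}
\varphi_x=(\rk x)f_\Orb+(\text{terms of degree}>2m),
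\end{equation}
where $f_\Orb$ is a homogeneous polynomial of degree $2m$ independent of $x$.
Let $\Delta$ be the Laplacian on $\tf$ with $\Delta e^\kappa=|\kappa|^2e^\kappa$.
Applying $\Delta^m$ to (\ref{eq:lead}) and evaluating at $0$, we get
\begin{equation}\label{eq:Lap}
|W|\sum_\kappa a_\kappa|\kappa|^{2m}=(\rk x)\,\Delta^mf_\Orb.
\end{equation}

{\it Step 3}. Let $\g_{\leqslant-2}\subset\n$ be the sum of the eigenspaces of
$\operatorname{ad}h$ with eigenvalues $\leqslant-2$. Set
$Z:=G\times^B\g_{\leqslant-2}$ and $x_0:=[\Str_Z]$. The variety $Z$ is a flag variety bundle over the
Jacobson-Morozov resolution of $\overline{\Orb}$. So $R\Gamma(Z,\Str_Z)=\C[\Orb]$, see
\cite{Hinich,McG,Panyushev}, and $\rk x_0=1$. By the Koszul resolution, the image of $x_0$ in
$K_0^{\tG}(\tN)$ is $\prod_{\alpha\in\Phi_h}(1-[\Str(\alpha)])$. So (\ref{eq:Lap}) for $x_0$
reads $|W|b_\Orb=\Delta^mf_\Orb$. This proves (1).

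{\it Step 4}. It remains to show that $\Delta^mf_\Orb\neq0$. Let $m_\mu$ be the multiplicity of
$V_\mu$ in $\C[\Orb]$ and let $c_\mu=|\mu+\rho|^2-|\rho|^2$. For $t>0$ set
$$\theta(t):=\sum_\mu m_\mu\dim V_\mu\,e^{-tc_\mu}.$$
The polynomials of degree $\leqslant j$ span a submodule of $\C[\Orb]$ whose dimension grows as
$j^{\dim\Orb}$ and on which $c_\mu=O(j^2)$. Taking $j=\lfloor t^{-1/2}\rfloor$, we find
$\epsilon>0$ such that
\begin{equation}\label{eq:lower}
\theta(t)\geqslant\epsilon\,t^{-\dim\Orb/2}\quad\text{for small }t.
\end{equation}

On the other hand, the virtual multiplicity of $V_\mu$ in $R\Gamma(\tN,\Str(\kappa))$ is
$\dim V_\mu[\kappa]$. Let $H_t=\sum_\mu\dim V_\mu\,e^{-tc_\mu}\operatorname{ch}V_\mu$ be the heat
kernel of the compact form of $\tG$, and let $T_c$ be the compact maximal torus. By Step 3,
$$\theta(t)=\frac1{|W|}\int_{T_c}H_t(s)\,\overline{\varphi_{x_0}(s)}\,ds.$$
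As $t\to0$, the kernel is exponentially small outside any neighborhood of $1$. Near $1$ we have
$$H_t(\exp i\xi)=\mathrm{const}\cdot t^{-\dim\g/2}e^{-|\xi|^2/4t}\big(1+O(t+|\xi|^2)\big).$$
The Gaussian integral of a homogeneous polynomial $f$ of degree $2m$ is proportional to
$\Delta^mf$. So if $\Delta^mf_\Orb=0$, then (\ref{eq:lead}) gives
$$\theta(t)=o(t^{-\dim\g/2+r/2+m})=o(t^{-\dim\Orb/2}).$$
This contradicts (\ref{eq:lower}).
\end{proof}

\subsection{Cells}\label{SS_cells}
We use the following results of Lusztig, \cite{Lu2,Lu4}. Let $h_{x,y,w}\in\Z[v^{\pm1}]$ be the
structure constants of the Kazhdan-Lusztig basis of the Hecke algebra of $W^a$, normalized to have
nonnegative coefficients. They are invariant under $v\mapsto v^{-1}$.

The $a$-function takes the value $m$ on $\cell$. The ring $J_\cell$ has a basis $\tau_w$,
$w\in\cell$, and the coefficient of $\tau_w$ in $\tau_x\tau_y$ is the coefficient of $v^m$ in
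$h_{x,y,w}$. The unit of $J_\cell$ is $\sum_{d\in\Duf_\Orb}\tau_d$. Finally,
$m=\ell(d)-2\deg P_{1,d}$ for $d\in\Duf_\Orb$. In particular,
\begin{equation}\label{eq:parity}
\ell(d)\equiv m\pmod 2.
\end{equation}

\section{Preliminaries on modular representations and bimodules}\label{S_bimod}
\subsection{The noncommutative Springer resolution}
In \cite[Section 1.5]{BM}, Bezrukavnikov and Mirkovi\'c construct a $G$-equivariant tilting bundle
$\Tilt$ on $\tN$ that contains $\Str$ as a direct summand. The algebra $\A:=\End(\Tilt)^{opp}$ is finite
over $\C[\Nilp]$ and has finite global dimension. The functor
$\mathcal F\mapsto\mathcal F^\flat:=\RHom(\Tilt,\mathcal F)$ is an equivalence
$D^b(\Coh\tN)\xrightarrow{\sim}D^b(\A\operatorname{-mod})$.

Let $\A_e$ be the fiber of $\A$ at $e$, and let $Y$ be the finite set of irreducible $\A_e$-modules.
The group $Z_G(e)$ acts on $Y$ through $A$. For $V\in Y$ and $\nu\in\Lambda$, set
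\begin{equation}\label{eq:hV}
h_V(\nu):=\sum_i(-1)^i\dim\operatorname{Ext}^i_\A(\Str(-\nu)^\flat,V).
\end{equation}
This is the Hilbert polynomial of the complex on $\tN$ corresponding to $V$, which is supported on
$\pi^{-1}(e)$. So it extends to a polynomial on $\Lambda_{\mathbb R}$. Since the line bundles are
$\tG$-equivariant, $h_V$ depends only on the $A$-orbit of $V$.

\begin{Thm}[\cite{BMR,BMR2,BM}]\label{Thm:BM}
Let $p\gg0$. There is an $A$-equivariant bijection $V\mapsto L_V$ between $Y$ and the set of
irreducible $U^\chi_\rho$-modules. For $\lambda$ as in (\ref{eq:alcove}), let $L_V(\lambda)$ be the
translation of $L_V$ from $\rho$ to $\lambda$.
\begin{enumerate}
\item $\dim L_V(\lambda)=p^Nh_V(\lambda/p)$.
\item The nonzero modules $L_V(\lambda)$ form a complete list of the irreducible
$U^\chi_\lambda$-modules without repetitions. If the inequalities (\ref{eq:alcove}) are strict, they
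are all nonzero.
\end{enumerate}
\end{Thm}

The bijection and the comparison with characteristic $0$ are in \cite[Sections 1.6, 1.7 and 5]{BM}.
Part (1) is the dimension formula of \cite[Section 6.2]{BMR}. Part (2) is the translation principle,
see \cite[Section 6.1]{BMR} and \cite{BMR2,Jantzen}.

Normalizations in these sources differ by twists and dualities. Ours can be read from the case of
$\mathfrak{sl}_2$ and $e=0$. There the summands of $\Tilt$ are $\Str$ and $\Str(-1)$. The two elements
of $Y$ correspond to $\Str_{\mathbb P^1}(-1)$ and $\Str_{\mathbb P^1}(-2)[1]$, with $h_V(\nu)=\nu$ and
$1-\nu$.

\begin{Lem}\label{Lem:fixed}
The group $A$ has a fixed point in $Y$.
\end{Lem}
\begin{proof}
The $\A$-module $\Str^\flat$ is projective and equivariant, and its endomorphism algebra is
$\C[\Nilp]$. So its completion at $e$ is a projective module with local endomorphism ring over a
semiperfect ring. Such a module has a unique irreducible quotient. This quotient is a fixed point.
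\end{proof}

\subsection{Perverse bimodules}
Let $\mathcal H$ be the derived category of $G$-equivariant modules over
$\A\otimes^L_{\C[\g]}\A^{opp}$ with finitely generated cohomology. It is monoidal with respect to
$\otimes^L_\A$. An object $\M\in\mathcal H$ defines the endofunctor of $D^b(\Coh^{\tG}\tN)$ that sends
$\mathcal F^\flat$ to $\M\otimes^L_\A\mathcal F^\flat$. Hence it defines an operator on $K_0^{\tG}(\tN)$.
We also let $W^a$ act on this group by
\begin{equation}\label{eq:action}
y[\Str(-\nu)]=[\Str(-y\nu)].
\end{equation}
The resulting representation of $\Z W^a$ is faithful, because a generic $\nu$ has trivial stabilizer.
Tensoring with a $G$-module $U$ acts as $z_U$.

The category $\mathcal H$ carries the perverse coherent t-structure of middle perversity, \cite{AB},
normalized so that $\A$ lies in the heart. Tensoring with $U$ is t-exact. Suppose that an object of the
heart is supported on $\overline{\Orb}$. Then its restriction to $\Nilp\setminus\partial\Orb$ is
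concentrated in cohomological degree $m$, and this restriction is an exact functor. The simple objects of
the heart are classified by pairs consisting of an orbit $\Orb$ and an irreducible $Z_G(e)$-equivariant
$\A_e$-bimodule $\mathcal B$. The corresponding object has support $\overline{\Orb}$, and its restriction is the
homogeneous bundle on $\Orb$ with fiber $\mathcal B$, placed in degree $m$.

Bezrukavnikov constructed a monoidal equivalence between $\mathcal H$ and the Iwahori-equivariant derived
category of the affine flag variety of the dual group, \cite[Theorem 1]{B_Hecke}. It matches perverse
sheaves with perverse bimodules and two-sided cells with supports, \cite[Section 11]{B_Hecke}; see also
\cite[Section 5]{BL}. Let $\M_w$ be the image of the simple perverse sheaf $\IC_w$. We use the equivalence
in the following form.

\begin{Thm}[\cite{B_Hecke}]\label{Thm:Bez}
The following is true.
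\begin{enumerate}
\item The $\M_w$, $w\in W^a$, are precisely the simple objects of the perverse heart. The support of
$\M_w$ is $\overline{\Orb}$ if and only if $w\in\cell$.
\item $\M_w$ acts on $K_0^{\tG}(\tN)$ as $C_w$.
\item $\M_x\otimes^L_\A\M_y$ is the direct sum of the objects $\M_w[i]$, with multiplicities given by the
coefficients of $v^i$ in $h_{x,y,w}$.
\end{enumerate}
\end{Thm}

Here (2) holds because the standard perverse sheaf labelled by $y$ goes to the affine braid group
functor for $y$, which acts by (\ref{eq:action}). Part (3) is the decomposition theorem. For $w\in\cell$,
we write $\mathcal B_w$ for the irreducible equivariant $\A_e$-bimodule corresponding to $\M_w$.

\section{Proofs of the main results}\label{S_proofs}
\subsection{Distinguished involutions}
The following statement is known to experts, compare with \cite{BO,BL}. We include a proof.

\begin{Lem}\label{Lem:Duflo}
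There is a bijection $d\mapsto Y_d$ between $\Duf_\Orb$ and the set of $A$-orbits in $Y$ such that
$\mathcal B_d\cong\bigoplus_{V\in Y_d}\End(V)$ as equivariant bimodules.
\end{Lem}
\begin{proof}
Set $\bar\A:=\A_e/\operatorname{rad}\A_e=\bigoplus_{V\in Y}\End(V)$. Let $R$ be the Grothendieck ring of
finite dimensional $Z_G(e)$-equivariant $\bar\A$-bimodules. It has the basis $[\mathcal B_w]$, $w\in\cell$.

Take $x,y\in\cell$ and restrict $\M_x\otimes^L_\A\M_y$ to $\Nilp\setminus\partial\Orb$. The result lives in
degrees $\leqslant2m$. Its cohomology in degree $2m$ is the bundle on $\Orb$ with fiber
$\mathcal B_x\otimes_{\bar\A}\mathcal B_y$. Now use (3) of Theorem \ref{Thm:Bez}. All summands are supported on
$\overline{\Orb}$, so only those with $w\in\cell$ survive the restriction. Among them, exactly the
$\M_w[-m]$ contribute in degree $2m$. By Section \ref{SS_cells}, this means that
$\tau_w\mapsto[\mathcal B_w]$ is a ring isomorphism $J_\cell\xrightarrow{\sim}R$.

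Comparing the units, we get $\sum_{d\in\Duf_\Orb}[\mathcal B_d]=[\bar\A]$. The irreducible equivariant summands of
$\bar\A$ are the sums of $\End(V)$ over the $A$-orbits in $Y$. The lemma follows.
\end{proof}

We define the family labelled by $d$ to be $\{L_V(\lambda)\mid V\in Y_d\}$. Pick $V\in Y_d$, and let
$Q_d\subset Q$ and $H_d\subset Z_G(e)$ be its stabilizers. Then $H_d$ is the semidirect product of
$Q_d$ and the unipotent radical of $Z_G(e)$.

\subsection{Stabilizers}
\begin{proof}[Proof of Theorem \ref{Thm:stab}]
The object $U\otimes\M_d$ is perverse and acts on $K_0^{\tG}(\tN)$ as $z_UC_d$. The action of $\Z W^a$ is
faithful. So, by (1) and (2) of Theorem \ref{Thm:Bez}, the coefficient of $C_d$ in $z_UC_d$ is the
composition multiplicity of $\M_d$ in $U\otimes\M_d$.

All composition factors are supported on $\overline{\Orb}$. Restricting to
$\Nilp\setminus\partial\Orb$ and taking the fiber at $e$, we see that this multiplicity equals that of
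$\mathcal B_d$ in $U\otimes\mathcal B_d$.

The group $H_d$ acts on $\End(V)$, which is a quotient of $\A_e$. Consider the functor
$$E\mapsto\Ind_{H_d}^{Z_G(e)}(E\otimes\End(V))$$
from $H_d$-modules to equivariant bimodules. It is exact. Every sub-bimodule of $E\otimes\End(V)$ has the
form $E'\otimes\End(V)$, so the functor sends distinct irreducibles to distinct irreducibles. By Lemma
\ref{Lem:Duflo}, it sends the trivial module to $\mathcal B_d$ and $U|_{H_d}$ to $U\otimes\mathcal B_d$. So the
multiplicity in question is that of the trivial module in $U|_{H_d}$. It equals $\dim U^{Q_d}$.
\end{proof}

\begin{Cor}\label{Cor:n}
We have $|Y_d|=n_d$.
\end{Cor}
\begin{proof}
Apply Theorem \ref{Thm:stab} to $U=\End(\St)$. Together with Lemma \ref{Lem:St}, it gives
$$\gamma_d=\dim\End(\St)^{Q_d}=|Y_d|\cdot\dim\End(\St)^Q.$$
By Lemma \ref{Lem:fixed}, we have $|Y_{d'}|=1$ for some $d'$. Hence
$\min_{d'}\gamma_{d'}=\dim\End(\St)^Q$, and this number is positive.
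\end{proof}

\subsection{Dimension polynomials}
Let $h_d$ denote the common value of the polynomials $h_V$, $V\in Y_d$.

\begin{Prop}\label{Prop:square}
For $d\in\Duf_\Orb$ and $\nu\in\Lambda_{\mathbb R}$, we have
$$\sum_y(-1)^{\ell(y)}P_{y,d}(1)\,|\nu-y\nu|^{2m}=b_\Orb\,|Y_d|\,h_d(\nu)^2.$$
\end{Prop}
\begin{proof}
Both sides are polynomials, so we may assume that $\nu\in\Lambda$. Set $\mathcal P:=\Str(-\nu)^\flat$.
Define $\mathcal G\in D^b(\Coh^{\tG}\tN)$ by $\mathcal G^\flat=\M_d\otimes^L_\A\mathcal P$. Its cohomology is
supported on $\pi^{-1}(\overline{\Orb})$. So $\mathcal G\otimes\Str(\nu)$ defines a class
$x\in K_0^{\tG}(\pi^{-1}(\overline{\Orb}))$. By (2) of Theorem \ref{Thm:Bez}, the image of $x$ in
$K_0^{\tG}(\tN)$ is
\begin{equation}\label{eq:class}
(-1)^{\ell(d)}\sum_y(-1)^{\ell(y)}P_{y,d}(1)\,[\Str(\nu-y\nu)].
\end{equation}

Let us compute $\rk x$. We have
$$R\pi_*(\mathcal G\otimes\Str(\nu))=\RHom_\A(\mathcal P,\M_d\otimes^L_\A\mathcal P).$$
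Represent $\mathcal P$ by a bounded complex of finitely generated projective $\A$-modules. Over
$\Nilp\setminus\partial\Orb$, the right hand side then becomes a bounded complex of vector bundles on $\Orb$.
Its fiber at $e$ is
$$\RHom_\A(\mathcal P,\mathcal B_d\otimes^L_\A\mathcal P)[-m]=
\bigoplus_{V\in Y_d}\RHom_\A(\mathcal P,V)\otimes(V^*\otimes^L_\A\mathcal P)[-m],$$
by Lemma \ref{Lem:Duflo}. The complex $V^*\otimes^L_\A\mathcal P$ is dual to $\RHom_\A(\mathcal P,V)$. So both
have Euler characteristic $h_d(\nu)$, see (\ref{eq:hV}). Therefore
$$\rk x=(-1)^m\,|Y_d|\,h_d(\nu)^2.$$

Now apply (1) of Proposition \ref{Prop:rank} to (\ref{eq:class}). The signs $(-1)^{\ell(d)}$ and $(-1)^m$
cancel by (\ref{eq:parity}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Put $\nu=\lambda/p$ in Proposition \ref{Prop:square} and divide by $b_\Orb$, which is nonzero by (2) of
Proposition \ref{Prop:rank}. Using Corollary \ref{Cor:n}, we get
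$$F_d(\lambda)=p^{2m}\,n_d\,h_d(\lambda/p)^2.$$
By (1) of Theorem \ref{Thm:BM}, for $V\in Y_d$ we have
$$\big(\dim L_V(\lambda)\big)^2=p^{2N-2m}F_d(\lambda)/n_d=p^{\dim\Orb}F_d(\lambda)/n_d.$$
This proves (2). It also shows that $L_V(\lambda)\neq0$ if and only if $F_d(\lambda)\neq0$. The
remaining claims follow from (2) of Theorem \ref{Thm:BM}, Lemma \ref{Lem:Duflo} and Corollary
\ref{Cor:n}.
\end{proof}

\subsection{Consequences and examples}
By \cite{Premet2}, the reduced enveloping algebra at $\chi$ is the matrix algebra of size
$p^{\dim\Orb/2}$ over the reduced W-algebra. So Theorem \ref{Thm:main} implies the following.

\begin{Cor}
The irreducible modules with central character $\lambda$ over the reduced W-algebra have dimensions
$\sqrt{F_d(\lambda)/n_d}$. The one-dimensional ones form the families with $F_d(\lambda)=n_d$, and the
$A$-stable one-dimensional ones correspond to the solutions of $F_d(\lambda)=n_d=1$.
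\end{Cor}

The last class contains the reductions mod $p$ of the W-algebra modules that come from the quantizations of
$\C[\Orb]$ in \cite{nilp_quant}. We finish by comparing our formulas with known cases.

\begin{Ex}
Let $\Orb$ be subregular. Then $m=1$ and $\Duf_\Orb$ consists of the simple reflections of $W^a$. For a
simple root $\alpha$, let $\n_\alpha$ be the nilradical of the corresponding minimal parabolic subalgebra.
If $\alpha$ is short, then the fiber of $G\times^B\n_\alpha$ over $e$ is a single line. So Proposition
\ref{Prop:rank} gives $b_\Orb=-|\alpha_{short}|^2$. Hence
$$F_{s_\alpha}(\lambda)=\frac{|\alpha|^2}{|\alpha_{short}|^2}\langle\lambda,\alpha^\vee\rangle^2,\qquad
F_{s_0}(\lambda)=(p-\langle\lambda,\theta^\vee\rangle)^2,$$
where $\theta$ is the highest short root and $s_0$ is the affine simple reflection. For
$\mathfrak{sl}_2$ we recover the dimensions $\lambda$ and $p-\lambda$.
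\end{Ex}

\begin{Ex}
Let $\g=\mathfrak{so}_5$, let $\Orb$ be subregular, and let $s$ be the reflection for the long simple
root $\alpha$. Then $Q=\operatorname{O}_2$, and the vector representation $U$ restricts to $Q$ as
$\det^{\oplus3}\oplus\,\C^2$. The left cell module of $s$ has the basis $\epsilon_i-\epsilon_{i+1}$,
$i\in\Z$, with $C_s=\epsilon_0-\epsilon_1$. The element $z_U$ acts by
$\epsilon_i\mapsto3\epsilon_i+\epsilon_{i+4}+\epsilon_{i-4}$. So $\dim U^{Q_s}=3$ by Theorem
\ref{Thm:stab}. It follows that $Q_s=\operatorname{SO}_2$ and $n_s=2$. Since
$F_s(\lambda)=2\langle\lambda,\alpha^\vee\rangle^2$, the family consists of two modules of dimension
$p^3\langle\lambda,\alpha^\vee\rangle$. This agrees with Jantzen's results, \cite{Jantzen}.
\end{Ex}

\end{document}
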